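\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{Conjecture}{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\CR}{CR}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\BB}{\mathbb B}

\begin{document}

\title{Every star flow is multi-singular hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every star vector field on a closed manifold is multi-singular hyperbolic, in any dimension and with no genericity assumption. This answers a question of Bonatti and da Luz. It follows that a chain recurrent class of an arbitrary star flow is singular hyperbolic exactly when its singularities have the same index. We also show that a star flow can have infinitely many chain recurrent classes in every dimension $d\ge3$, but not on a surface.
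\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$. A $C^1$ vector field $X$ on $M$ has a flow $\phi_t$ and a tangent flow $\Phi_t$. Outside the set $\Sing(X)$ of singularities, $\Phi_t$ induces the \emph{linear Poincar\'e flow} $\psi_t$ on the normal bundle $X^\perp$. The \emph{index} of a hyperbolic singularity or periodic orbit is its stable dimension for $\Phi_t$ or $\psi_t$, respectively.

A compact invariant set is \emph{chain transitive} if any two of its points are joined, inside the set, by pseudo-orbits with arbitrarily small jumps. The maximal chain transitive sets are the \emph{chain recurrent classes}, and their union is $\CR(X)$. A class is \emph{nontrivial} if it is neither a singularity nor a periodic orbit.

One calls $X$ a \emph{star} vector field if all singularities and periodic orbits of all vector fields $C^1$ near $X$ are hyperbolic. The condition comes from the work of Liao and Ma\~n\'e on the stability conjecture. Without singularities it implies Axiom A and the no-cycle condition, by Gan and Wen \cite{GW}. The geometric Lorenz attractor \cite{GuW} shows that singularities require a weaker notion, which was introduced in dimension three by Morales, Pacifico and Pujals \cite{MPP}.

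\begin{Definition}
A compact invariant set is \emph{positively singular hyperbolic} if $\Phi_t$ has over it a dominated splitting $E^{ss}\oplus E^{cu}$, with $E^{ss}$ uniformly contracted and the area of all planes in $E^{cu}$ uniformly expanded. It is \emph{negatively singular hyperbolic} if this holds for $-X$. It is \emph{singular hyperbolic} if it is a disjoint union of two possibly empty sets, one of each kind.
\end{Definition}

\begin{Conjecture}[Zhu, Gan and Wen \cite{ZGW}]
For every star vector field, $\CR(X)$ is singular hyperbolic and has finitely many classes.
\end{Conjecture}

Shi, Gan and Wen \cite{SGW} proved that, for a \emph{generic} star vector field, a class is singular hyperbolic if its singularities have the same index. The index assumption is necessary, and it can fail: see Bautista and Morales \cite{BM}, and da Luz \cite{dL} for a robust example. Bonatti and da Luz \cite{BdL} then found a notion which allows different indices. We use the formulation of Crovisier, da Luz, Yang and Zhang \cite{CdLYZ}.

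\begin{Definition}
A singularity $\sigma$ in a class $C$ is \emph{Lorenz-like}, of \emph{periodic index} $\Ind_p(\sigma)=j$, if there is an invariant splitting $T_\sigma M=E^{ss}\oplus E^c\oplus E^{uu}$ of dimensions $j,1,d-1-j$ with the following properties. The exponent $\lambda^c$ of $E^c$ is nonzero, those of $E^{ss}$ are less than $-|\lambda^c|$, and those of $E^{uu}$ are greater than $|\lambda^c|$. Moreover, $W^{ss}(\sigma)\cap C=\{\sigma\}$ if $\lambda^c<0$, and $W^{uu}(\sigma)\cap C=\{\sigma\}$ if $\lambda^c>0$.
\end{Definition}

Following the sign of the saddle value, we call $\sigma$ \emph{positive} if $\lambda^c<0$ and \emph{negative} if $\lambda^c>0$. Its index is then $j+1$ or $j$, respectively.

\begin{Definition}\label{d:msh}
A class $C$ is \emph{multi-singular hyperbolic} if, for some $i$:
\begin{enumerate}
\item $\psi_t$ has a dominated splitting $E\oplus F$ over $C\setminus\Sing(X)$ with $\dim E=i$;
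\item there are $\eta,T>0$ and a compact isolating neighborhood $V$ of $C\cap\Sing(X)$ such that $\|\psi_t|_{E(x)}\|<e^{-\eta t}$ and $\|\psi_{-t}|_{F(\phi_tx)}\|<e^{-\eta t}$ whenever $t>T$ and $x,\phi_tx\in C\setminus V$;
\item every singularity in $C$ is Lorenz-like of periodic index $i$.
\end{enumerate}
The vector field is multi-singular hyperbolic if each of its classes is multi-singular hyperbolic or is a hyperbolic singularity.
\end{Definition}

Such vector fields are star, and they form an open and dense subset of the star vector fields \cite{BdL,CdLYZ}. Bonatti and da Luz asked whether every star vector field is multi-singular hyperbolic \cite[Question 1]{BdL}. Bohorquez, da Luz and Jaque \cite{BdLJ} answered this in dimension three, for robustly chain transitive classes, and whenever all critical elements near the class robustly have one periodic index. We answer it in general.

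\begin{ThmA}
A $C^1$ vector field on $M$ is star if and only if it is multi-singular hyperbolic.
\end{ThmA}

This removes the genericity from the main theorem of \cite{SGW}.

\begin{ThmB}
Let $X$ be any star vector field. A chain recurrent class of $X$ is singular hyperbolic if and only if its singularities have the same index. Every Lyapunov stable class satisfies this condition. If all classes satisfy it, then $\CR(X)$ is singular hyperbolic.
\end{ThmB}

We also decide the finiteness part of the conjecture.

\begin{ThmC}
The conjecture holds on surfaces. On every closed manifold of dimension $d\ge3$ there is a smooth star vector field whose chain recurrent set is singular hyperbolic and has infinitely many classes.
\end{ThmC}

Finiteness for \emph{generic} star flows is a different question, which we do not treat; see \cite{PYY,RV}.

In \cite{SGW}, genericity serves to make two heteroclinic connections, one after the other. We replace this step by a procedure which shortens a periodic orbit while keeping its index and a prescribed segment. Shadowing bounds the period by $D^{7/4}$, where $e^{-D}$ is the distance to the singularities. Since $7/4<2$, the visits to a singularity leave a wide range of scales unused. There a small perturbation cuts out the deep visits and halves $D$, and the two operations can be repeated.

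Several ingredients are borrowed. Starting from an extreme index, and perturbing in an unused range of scales, are ideas of Ma\~n\'e \cite{Ma1,Ma2}. Shadowing between hyperbolic times goes back to Liao \cite{L85} and Gan \cite{Gan}. Our use of it is close to that of Bonatti, Gan and Yang \cite{BGY}, who treat diffeomorphisms with one uniform bundle. The two rescalings of $\psi_t$ are adapted from \cite{BdL}.

Section 3 deduces the positive results from two technical theorems. The first is proved in Sections 4 and 5, and the second in Section 6. The example is in Section 7.

\section{Preliminaries}

\subsection{Known results on star flows}

The stable and unstable bundles of $\psi_t$ over a periodic orbit are denoted by $E$ and $F$, and $m(\cdot)$ is the mini-norm. A \emph{period} may be any positive multiple of the least period.

\begin{Lemma}[Liao \cite{L79}; see \cite{GW}]\label{l:liao}
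For a star vector field $X$ there are $\eta,T>0$ and a neighborhood of $X$ in which every periodic orbit satisfies the following.
\begin{enumerate}
\item $\|\psi_t|_{E(x)}\|\le e^{-2\eta t}\,m(\psi_t|_{F(x)})$ for all $t\ge T$.
\item If a period $\pi$ is cut into segments with initial points $x_k$ and durations $\tau_k\ge T$, then
\[
\sum_k\log\|\psi_{\tau_k}|_{E(x_k)}\|\le-\eta\pi,\qquad
\sum_k\log m(\psi_{\tau_k}|_{F(x_k)})\ge\eta\pi .
\]
\end{enumerate}
\end{Lemma}

The next statement collects parts of \cite{SGW} which do not use genericity: Theorem 3.6, Lemma 4.4 with the proof of Lemma 4.2, and Theorem 5.6.

\begin{Theorem}\label{t:sgw}
Let $C$ be a nontrivial class of a star vector field $X$.
\begin{enumerate}
\item Every singularity $\sigma\in C$ is Lorenz-like. It is a limit of periodic points of index $\Ind_p(\sigma)$ of vector fields tending to $X$.
\item If $\mu$ is an ergodic measure on $C$ with $\mu(\Sing(X))=0$, then all exponents of $\psi_t$ for $\mu$ are nonzero. If $j$ of them are negative, $C$ contains a periodic orbit of index $j$.
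\end{enumerate}
\end{Theorem}

We call $j$ the periodic index of $\mu$. The periodic index of $\delta_\sigma$ is $\Ind_p(\sigma)$.

\subsection{Connecting lemmas}

We use the uniform version of Hayashi's connecting lemma and the local connecting lemma for pseudo-orbits. See also \cite[Section 2.3]{STW} for their statements for flows.

\begin{Lemma}[\cite{WX,Wen}]\label{l:hay}
Let $z$ be neither singular nor periodic for $X$, and let $\cU$ be a neighborhood of $X$. There are $L,\delta_0>0$, $\varrho>1$ and a neighborhood $\cU_1$ of $X$ with the following property. Let $Z\in\cU_1$, $\delta\le\delta_0$, and let $p,q$ lie outside the tube $\phi^Z_{[0,L]}(B(z,\delta))$. If the forward $Z$-orbit of $p$ and the backward $Z$-orbit of $q$ meet $B(z,\delta/\varrho)$, then $q$ is on the forward orbit of $p$ for some $Y\in\cU$ equal to $Z$ outside the tube.
\end{Lemma}

\begin{Lemma}[\cite{BC,Cro}]\label{l:bc}
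Let $\Lambda$ be a chain transitive set of a star vector field $X$, and let $x\in\Lambda$ be regular. For any neighborhood $U$ of $\Lambda$, there are vector fields arbitrarily near $X$ with a periodic orbit through $x$ contained in $U$.
\end{Lemma}

\subsection{Periodic orbits near a class}

Fix a star vector field $X$ and a nontrivial class $C$. A periodic orbit $Q$ of $Y$ is \emph{$\varepsilon$-close} if $\|Y-X\|_{C^1}<\varepsilon$ and $Q$ meets the $\varepsilon$-neighborhood of $C$. Hausdorff limits of such orbits as $\varepsilon\to0$ are chain transitive for $X$, hence contained in $C$.

Throughout, \emph{close} means $\varepsilon$-close for a sufficiently small $\varepsilon$, and the parameter $D$ is sufficiently large. The letters $K$ and $c$ denote positive constants which depend only on $X$ and $C$ and may change from line to line.

Let $\cB^j$ be the set of limits, as $\varepsilon\to0$, of the tangent lines to $\varepsilon$-close orbits of index $j$. It is a compact invariant subset of the projective tangent bundle. Let $C^j\subset C$ be its projection, and put $\cB=\bigcup_j\cB^j$. The linear Poincar\'e flow extends continuously to the projective bundle \cite{LGW}. By Lemma \ref{l:liao} it has a dominated splitting $E\oplus F$ over $\cB^j$ with $\dim E=j$. This splitting is continuous, and it is the limit of the splittings of close orbits of index $j$.

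The \emph{depth} of a regular point of $Y$ is $h(x)=\log(K_0/|Y(x)|)$, with $K_0$ fixed so that $h\ge1$. The depth of a set is the supremum of $h$ on it. The function $h$ is uniformly Lipschitz along orbits, and near a singularity it differs by a bounded amount from minus the logarithm of the distance to it.

Choose a bump function $\chi_+$ supported near the positive singularities of $C$ and equal to $1$ around them. Choose $\chi_-$ likewise for the negative ones, and put $H_\pm=2\chi_\pm h$. Define, at a point $x$,
\[
\psi^*_t=e^{h(\phi_tx)-h(x)}\psi_t,\qquad
\psi^\pm_t=e^{H_\pm(x)-H_\pm(\phi_tx)}\psi^*_t .
\]
Thus $\psi_t^*$ is Liao's scaled flow. Near a positive singularity, $\psi^-_t=\psi^*_t$, while $\psi^+_t$ measures the growth of area of planes containing the flow direction. Near a negative one the roles are exchanged. The logarithmic derivatives of the scalar factors depend continuously on $Y$ and on the flow direction, so these cocycles extend to $\cB$.

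\begin{Lemma}\label{l:lines}
Over a positive singularity, the lines of $\cB$ lie in $E^{cu}=E^c\oplus E^{uu}$. Over a negative one, they lie in $E^{ss}\oplus E^c$.
\end{Lemma}

\begin{proof}
The argument is that of \cite{LGW}. Suppose that $\sigma$ is positive and that $L\in\cB$ over $\sigma$ is not in $E^{cu}$. Replacing $L$ by a backward iterate, we may assume that it is interior to a narrow cone around $E^{ss}$. On a small ball about $\sigma$ this cone field is backward invariant for all $Y$ near $X$. Follow backward the periodic orbits which define $L$ until they reach the boundary of the ball. The times needed tend to infinity. We obtain a limit point $x\in C\setminus\{\sigma\}$ whose forward orbit stays in the ball and is tangent to the cone. Then $x\in W^{ss}(\sigma)$, a contradiction. For negative $\sigma$, reverse time.
\end{proof}

The periodic index of an ergodic measure on $\cB$ is that of its projection.

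\begin{Lemma}\label{l:exp}
For an ergodic measure on $\cB$ of periodic index $k$, the cocycle $\psi^-_t$ has at least $k$ negative exponents and $\psi^+_t$ has at least $d-1-k$ positive exponents. Consequently, on a compact invariant subset of $\cB^j$:
\begin{enumerate}
\item if all ergodic measures have periodic index $\le j$, then $\psi^+_t$ expands $F$ uniformly;
\item if all have periodic index $\ge j$, then $\psi^-_t$ contracts $E$ uniformly.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a measure giving no mass to the singularities, the scalar factors have zero exponent by recurrence, and Theorem \ref{t:sgw} applies. Over a positive singularity the line $L$ lies in $E^{cu}$. Hence $\psi^-_t=\psi_t^*$ contracts the projection of $E^{ss}$, and $\psi^+_t$ expands $E^{cu}/L$. The negative case is symmetric.

By domination, $E$ carries the $j$ lowest exponents and $F$ the others. A continuous cocycle over a compact set whose exponents are negative for all ergodic measures is uniformly contracting. This gives the two consequences.
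\end{proof}

\section{Reduction to two technical theorems}

Let
\[
i=\max\{j:\ C^j\ne\emptyset\}.
\]
By Theorem \ref{t:sgw}, every ergodic measure on $C$ has periodic index at most $i$. Close orbits also have index at most $i$.

\begin{Theorem}\label{t:top}
Every ergodic measure on $C^i$ has periodic index $i$.
\end{Theorem}

\begin{Theorem}\label{t:all}
$C^i=C$.
\end{Theorem}

\begin{proof}[Proof of Theorem A]
One implication is known \cite{BdL,CdLYZ}. For the other, trivial classes are hyperbolic, so consider a nontrivial class $C$. By Theorem \ref{t:all}, $\cB^i$ contains the flow direction at every regular point of $C$. This gives item 1 of Definition \ref{d:msh}. By Theorem \ref{t:top} and Lemma \ref{l:exp}, $\psi^-_t$ contracts $E$ and $\psi^+_t$ expands $F$ uniformly. If both ends of a segment lie outside a fixed neighborhood of the singularities, $\psi^\pm_t$ and $\psi_t$ differ along it by a bounded factor. This gives item 2. Item 3 follows from Theorems \ref{t:sgw}, \ref{t:top} and \ref{t:all}.
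\end{proof}

\begin{proof}[Proof of Theorem B]
Trivial classes are singular hyperbolic. A nontrivial class meets $W^s(\sigma)\setminus\{\sigma\}$ and $W^u(\sigma)\setminus\{\sigma\}$ for each of its singularities $\sigma$. By \cite[Theorem C]{CdLYZ}, such a set is singular hyperbolic if and only if it is multi-singular hyperbolic and its singularities have the same index. So the first assertion follows from Theorem A.

Suppose that a nontrivial Lyapunov stable class $C$ contains a negative singularity $\sigma$. Since $W^u(\sigma)\subset C$, we have $E^{uu}=0$, so $i=d-1$. A positive singularity in $C$ would then be a sink, which is impossible. Thus all singularities of $C$ have the same sign, hence the same index.

Finally, singular hyperbolicity passes to the maximal invariant set of a small neighborhood. By Conley theory and compactness, $\CR(X)$ is a finite disjoint union of compact invariant sets, each contained in such a neighborhood of one class. This gives the last assertion.
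\end{proof}

\begin{proof}[Proof of Theorem C for surfaces]
Singularities in nontrivial classes are saddles, so Theorem B applies to every class. A class without singularities is hyperbolic, hence is a periodic sink or source. A star flow has only finitely many of these \cite{L89}, and only finitely many singularities.
\end{proof}

\section{Analysis of the visits to a singularity}

Fix a singularity $\sigma\in C$, put $j=\Ind_p(\sigma)$, and let $Q$ be a close orbit of $Y$, of any index. We use a fixed chart, translated so that the continuation of $\sigma$ is the origin. Write $z=(z^s,z^u)$ according to the hyperbolic splitting of $DX(\sigma)$, and take an adapted Euclidean norm. Let $\BB(r)$ be the closed ball of radius $r$.

On a small fixed ball $\BB(\rho)$, the function $V(z)=|z^u|^2-|z^s|^2$ has derivative at least $c|z|^2$ along $Y$. We recall a standard consequence of the variation of constants formula. For every $\tau>0$, there is a unique solution on $[0,\tau]$ with prescribed small values of $z^s(0)$ and $z^u(\tau)$, and it depends continuously on these data and on $\tau$. Two solutions in $\BB(\rho)$ satisfy
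\begin{equation}\label{e:bvp}
|z(t)-\tilde z(t)|\le Ke^{-ct}|z^s(0)-\tilde z^s(0)|+Ke^{-c(\tau-t)}|z^u(\tau)-\tilde z^u(\tau)|.
\end{equation}

A \emph{visit} is a maximal segment of $Q$ in $\BB(\rho)$. Put $g=D^{1/6}$. A radius $r\in[e^{-D/3},e^{-D/4}]$ is \emph{$D$-free} for a segment $J$ of $Q$ if every visit meeting $J$ either misses $\BB(3r)$ or meets $\BB(re^{-g})$.

\begin{Lemma}\label{l:free}
Every segment of duration $|J|\le D^{9/5}$ has a $D$-free radius.
\end{Lemma}

\begin{proof}
A visit reaching $\BB(3e^{-D/4})$ lasts at least $cD$, so at most $KD^{4/5}$ of them meet $J$. Their values of $-\log\min|z|$ miss a subinterval of $[D/4,D/3]$ of length $cD^{1/5}$, and this exceeds $g+\log3$.
\end{proof}

Fix such a radius. The \emph{core} of a visit meeting $\BB(re^{-g})$ is the segment between its first and last points of norm $r$. It lasts at least $cg$, and it lies in $\BB(Kr)$ by \eqref{e:bvp}. A \emph{link} is a segment of $J$ from the end of one core to the start of the next. It lasts at least $cD$. When $J$ is the whole orbit, we read it cyclically.

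A segment has \emph{type $(j,R)$} if the singular values $s_1\le\dots\le s_{d-1}$ of the linear Poincar\'e map along it satisfy
\[
s_j\le e^R,\qquad s_{j+1}\ge e^{-R}.
\]
A condition is void if its subscript is out of range. Adding or removing a piece of duration $t$ at one end costs at most $Kt$ in $R$. A period $\pi\ge T$ of an orbit of index $j$ has type $(j,0)$.

\begin{Lemma}\label{l:type}
\begin{enumerate}
\item If a period $\pi$ of $Q$ is cut into $n$ segments of duration at least $T$ and type $(j,R)$, and $nR<\eta\pi$, then $Q$ has index $j$.
\item A segment of a close orbit which lies in $\BB(Kr)$ and has both ends on $\partial\BB(r)$ has type $(j,K)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If the index exceeds $j$, then $\|\psi|_E\|\ge s_{j+1}\ge e^{-R}$ on each segment, contrary to Lemma \ref{l:liao}. If it is less than $j$, use $m(\psi|_F)\le s_j$.

For item 2, reversing time if necessary, assume that $\sigma$ is positive. By Lemma \ref{l:lines}, the flow direction along the segment lies in a narrow cone around $E^{cu}$. At the initial point choose a subspace of dimension $d-j$ in this cone, containing the flow direction. Its images stay in a narrow cone, where areas of planes are expanded up to a constant factor. The speeds at the two ends are comparable. Hence $|\psi v|\ge c|v|$ on a normal subspace of dimension $d-1-j$.

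The backward images of $E^{ss}$, placed at the final point, are expanded and stay uniformly transverse to the flow. Hence $|\psi^{-1}v|\ge c|v|$ on a normal subspace of dimension $j$.
\end{proof}

\begin{Lemma}\label{l:close}
Every link has type $(j,Kg)$. Moreover, there is a vector field $Y'$ with $\|Y'-Y\|_{C^1}\le Ke^{-cg}$, equal to $Y$ near the link and outside $\BB(3r)\setminus\BB(r/3)$, which has a periodic orbit of index $j$ made of the link and of a segment in $\BB(Kr)$ of duration at most $Kg$.
\end{Lemma}

\begin{proof}
Let the link go from $b$ to $a$. Take $\tau_1=cg$ smaller than the durations of the core ending at $b$ and of the core starting at $a$. For $\tau\ge\tau_1$ let $z_\tau$ be the solution with $z_\tau^s(0)=a^s$ and $z_\tau^u(\tau)=b^u$. It lies in $\BB(Kr)$. Fix a small constant $t_0>0$. Applying \eqref{e:bvp} on $[0,\tau_1]$ and on $[\tau-\tau_1,\tau]$ gives
\[
|z_\tau(t_0)-\phi_{t_0}(a)|+|z_\tau(\tau-t_0)-\phi_{-t_0}(b)|\le Kre^{-cg}.
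\]

Let $\vartheta\ge0$ be a smooth function supported in $(0,t_0)$ with integral $1$. Solve $\zeta'=Y(\zeta)+\vartheta(t)w$ with $\zeta(0)=a$. Since $t_0$ is small, the derivative of $w\mapsto\zeta(t_0)$ is within $1/2$ of the identity. So there is a unique small $w$ with $\zeta(t_0)=z_\tau(t_0)$. It satisfies $|w|\le Kre^{-cg}$ and is continuous in $\tau$. Do the same backward from $b$ on $[\tau-t_0,\tau]$, and put $\zeta=z_\tau$ in between.

We obtain a curve $\zeta:[0,\tau]\to\BB(Kr)$ from $a$ to $b$ with $\zeta'=Y(\zeta)+f(t)$. The term $f$ is supported in the interiors of the two end intervals, where $r/2\le|\zeta|\le2r$, and $|f|+|f'|\le Kre^{-cg}$. The function $V\circ\zeta$ is strictly increasing, with derivative at least $cr^2$ on those intervals. Define $\tilde f$ by $\tilde f(V(\zeta(t)))=f(t)$, extended by zero, and set
\[
Y_\tau(z)=Y(z)+\chi(|z|/r)\,\tilde f(V(z)),
\]
where $\chi$ is supported in $(1/3,3)$ and equals $1$ on $[1/2,2]$. Then $\|Y_\tau-Y\|_{C^1}\le Ke^{-cg}$, and $Y_\tau$ is $C^1$ continuous in $\tau$.

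The curve $\zeta$ is an orbit segment of $Y_\tau$. As $r$ is free, the link meets $\BB(3r)$ only in the visit of $b$, where $V\ge V(b)$, and in the visit of $a$, where $V\le V(a)$. So $Y_\tau=Y$ near the link. The link and $\zeta$ therefore form a periodic orbit $Q_\tau$ of $Y_\tau$, which is close.

By Lemma \ref{l:type}(2), a period of $Q_\tau$ has type $(j,R)$ with $R$ independent of $\tau$. By Lemma \ref{l:type}(1), its index is $j$ for large $\tau$. All $Q_\tau$ are hyperbolic, so by continuity they all have index $j$. Take $Y'=Y_{\tau_1}$. The link is a period of $Q_{\tau_1}$ with a piece of duration $\tau_1$ removed, so it has type $(j,Kg)$.
\end{proof}

\begin{Lemma}\label{l:index}
\begin{enumerate}
\item If $r$ is $D$-free for the whole orbit $Q$, and $Q$ has a core, then $Q$ has index $j$.
\item Suppose that $Q$ has index greater than $j$ and depth at most $D+1$. Let $J$ be a segment with $|J|\le D^{6/5}$ whose ends lie near $\sigma$ at depth at least $D^{2/3}-1$. If $J$ is cut into steps with initial points $x_k$ and durations $\tau_k\in[1/2,3]$, then
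\[
\sum_k\log\|\psi^*_{\tau_k}|_{E(x_k)}\|\ge-KD-KD^{-5/9}|J| .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
In item 1, a period $\pi$ consists of at most $K\pi/D$ cores and links, each of type $(j,Kg)$. Since $g/D$ is small, Lemma \ref{l:type}(1) applies.

For item 2, Lemma \ref{l:free} gives a $D^{2/3}$-free radius for $J$; the corresponding $g$ is $D^{1/9}$. The ends of $J$ lie in cores, and cores last at most $KD$ by \eqref{e:bvp} and the bound on the depth. Apart from these two partial cores, $J$ consists of at most $KD^{-2/3}|J|$ cores and links. On each of them $\psi^*$ is comparable to $\psi$, and $\dim E>j$, so $\log\|\psi^*|_E\|\ge-KD^{1/9}$. The estimate follows by submultiplicativity, with a further loss of $K$ at each point of subdivision.
\end{proof}

\section{Shortening the periodic orbits of top index}

In this section we prove Theorem \ref{t:top}. It is clear if $i=0$, so assume $i\ge1$. All periodic orbits considered are close and have index $i$. Call a singularity of $C$ \emph{low} if its periodic index is less than $i$. Write $H_+=H'+H''$, where $H''$ is the part supported near the low singularities and $H'$ is the rest.

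\subsection{Hyperbolic times and blocks}

Put
\[
a(x,\tau)=\log\|\psi^*_\tau|_{E(x)}\|,\qquad b(x,\tau)=\log m(\psi^*_\tau|_{F(x)}).
\]
By the maximality of $i$ and Lemma \ref{l:exp}, $\psi^+_t$ expands $F$ uniformly over $\cB^i$. By the same lemma, $\psi^*_t$ contracts $E$ uniformly on the part of $\cB^i$ over a positive singularity which is not low.

Change the unit of time, keeping $h$ unchanged, so that $T\le1/2$ and both estimates take effect by time $1$. Then there is $\lambda\in(0,\eta/8)$ such that, on our orbits and for $\tau\in[1,2]$,
\begin{align}
&a(x,\tau)+\lambda\le b(x,\tau)-\lambda,\label{e:dom}\\
&b(x,\tau)\ge2\lambda+H_+(\phi_\tau x)-H_+(x),\label{e:F}\\
&a(x,\tau)>-\lambda\ \Longrightarrow\ H'(\phi_\tau x)\le K.\label{e:E}
\end{align}
If $F=0$, let $b$ be a large constant. In all cases $|a|,|b|\le K$.

If $d(x,y)\le\beta|Y(x)|$, the flow directions at $x$ and $y$ differ by at most $K\beta$. So the continuity of the splitting over $\cB^i$ has the following consequence.

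\medskip\noindent$(*)$ \emph{Given $\kappa>0$, let $\varepsilon$ and $\beta$ be small enough. If $x,y$ lie on $\varepsilon$-close orbits of $Y$ of index $i$, and $d(x,y)\le\beta|Y(x)|$, then their splittings differ by at most $\kappa$. Also $|a(x,\tau)-a(y,\tau')|\le\kappa$ when $\tau\in[1,2]$ and $|\tau-\tau'|\le\beta$.}
\medskip

Choose any base point on $Q$ and any period $\pi\ge1$. Cut the period into steps of duration $1$, except for a last step of duration in $[1,2)$. This gives periodic sequences $x_k,\tau_k$, $a_k=a(x_k,\tau_k)$ and $b_k=b(x_k,\tau_k)$, for $k\in\mathbb Z$. Define $A_k,B_k$ by $A_0=B_0=0$ and
\[
A_{k+1}-A_k=a_k+\lambda,\qquad B_{k+1}-B_k=b_k-\lambda .
\]
By Lemma \ref{l:liao}, $A$ decreases and $B$ increases over a period. An index $k$ is a \emph{record} if $B_l\le B_k$ for all $l\le k$. A record is a \emph{hyperbolic time} if also $A_l\le A_k$ for all $l\ge k$.

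If $m$ is a record, the first index $q\ge m$ at which $A$ attains its maximum over $[m,\infty)$ is a hyperbolic time. Indeed, \eqref{e:dom} gives $B_q-B_l\ge A_q-A_l\ge0$ for $m\le l\le q$. So the hyperbolic times form a nonempty periodic set. A \emph{block} is an interval $[p,q]$ between consecutive hyperbolic times, or the corresponding orbit segment.

\begin{Lemma}\label{l:block}
Let $[p,q]$ be a block, and let $m$ be the first index after $p$ with $B_m\ge B_p$. Then $m\le q$, $A_m\le A_q\le A_p$, and
\[
\lambda(m-p)\le K+H_+(x_p)-H_+(x_m),\qquad H'(x_q)\le H'(x_m)+K .
\]
\end{Lemma}

\begin{proof}
The index $m$ is the first record after $p$. Hence $q$ is the first index at which $A$ attains its maximum over $[m,\infty)$. This gives $A_m\le A_q$, and $A_q\le A_p$ holds by definition. We have $B_m-B_p\le K$, so summing \eqref{e:F} gives the first displayed inequality. The second is trivial if $q=m$. If $q>m$, then $A_q>A_{q-1}$ and \eqref{e:E} applies.
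\end{proof}

\subsection{Shadowing}

A segment $\phi^{Y'}_{[0,\ell']}(y)$ \emph{$\beta$-follows} $\phi^Y_{[0,\ell]}(x)$ if there is an increasing homeomorphism $\theta:[0,\ell]\to[0,\ell']$, with difference quotients in $[1-\beta,1+\beta]$, such that
\[
d\big(\phi^Y_tx,\phi^{Y'}_{\theta(t)}y\big)\le\beta\,|Y(\phi^Y_tx)|\qquad\text{for all }t .
\]
We need Liao's shadowing lemma \cite{L85} with jumps allowed near the singularities. The proof uses the weights of \cite{Gan}.

\begin{Lemma}\label{l:shadow}
Let $\beta$ be small. Take a finite cyclic sequence of blocks of $Q$ in which the end $x$ of each block and the start $x'$ of the next satisfy $d(x,x')\le\beta|Y(x)|$. Then $Y$ has a periodic orbit of index $i$ with a period made of segments which $K\beta$-follow these blocks in order.
\end{Lemma}

\begin{proof}
Number the steps of the blocks cyclically. Parametrize a section at $x_k$ by $v\mapsto\exp_{x_k}(|Y(x_k)|v)$, where $v\perp Y(x_k)$. Let $P_k$ be the holonomy to the next section, with flight time near $\tau_k$.

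Given $\kappa>0$, for small $\varepsilon$ and $\beta$ the maps $P_k$ are defined on a ball of uniform radius. There $DP_k$ is within $\kappa$ of $\psi^*_{\tau_k}$, and the flight time is within $K(\beta+|v|)$ of $\tau_k$. These are Liao's estimates; see \cite[Section 2.2]{GY}. They are uniform in $Y$. Indeed, in the rescaled charts $Y$ has norm $1$ at the origin and bounded derivative, and $DY$ is within $\varepsilon$ of the uniformly continuous $DX$. Inside a block $P_k(0)=0$, and at a jump $|P_k(0)|\le K\beta$. At a jump we identify the two splittings by a map near the identity, using $(*)$.

On a block $[p,q]$ put
\[
w_k=\exp\max\{A_k-A_p,\ B_k-B_q\}.
\]
Then $w_k\le1$ and $w_p=w_q=1$. By \eqref{e:dom},
\[
a_k+\lambda\le\log(w_{k+1}/w_k)\le b_k-\lambda .
\]
So the map $v\mapsto w_{k+1}^{-1}P_k(w_kv)$ is the sum of two terms. The first is linear, respects the splittings, contracts $E$ by $e^{-\lambda}$ and expands $F$ by $e^\lambda$. The second is $K\kappa$-Lipschitz and has norm at most $K\beta$ at the origin.

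Take $\kappa$ small. Solving for the $E$-components forward and for the $F$-components backward, the contraction principle gives a periodic sequence $v_k$ for these maps with $|v_k|\le K\beta$. The derivatives along it are hyperbolic with stable dimension $i$, by the cone criterion. The points $w_kv_k$ lie on the required orbit.
\end{proof}

\begin{Proposition}\label{p:short}
Suppose that $Q$ has depth at most $D$.
\begin{enumerate}
\item Let $I$ be a segment of $Q$ with $|I|\le D^{13/12}$. Then $Y$ has a periodic orbit of index $i$, depth at most $D+1$ and period at most $KD^{7/4}$, with a segment which $KD^{-1/(12d)}$-follows $I$.
\item If $C^i$ contains no low singularity, every block of $Q$ has at most $KD$ steps.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\beta$ be small. The points of depth at most $D$ are covered by $KD\beta^{-d}$ cells, such that $d(x,x')\le\beta|Y(x)|$ for any $x,x'$ in one cell. Regard each block of $Q$ as an edge from the cell of its start to the cell of its end. The orbit $Q$ is a closed walk in this graph.

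Take the consecutive blocks which cover $I$, and complete them to a closed walk by a shortest return path. The return path has at most $KD\beta^{-d}$ edges. Let $N$ be the total number of blocks in the closed walk and $n$ its number of steps. Let $Q'$ be the orbit given by Lemma \ref{l:shadow}. It has depth at most $D+1$ and a period between $n/2$ and $3n$.

By $(*)$, each $a_k$ is within $\lambda/2$ of the corresponding number for $Q'$. Lemma \ref{l:liao} applied to $Q'$ therefore gives $\sum_k(a_k+\lambda)\le-\eta n/4$. By Lemma \ref{l:block}, a block contributes $A_q-A_p\ge A_m-A_p\ge-K(m-p)$ to this sum. Hence
\begin{equation}\label{e:n}
n\le K\sum_{\text{blocks}}(m-p).
\end{equation}
Lemma \ref{l:block} also gives
\begin{equation}\label{e:tel}
\lambda(m-p)\le K+H''(x_p)+H'(x_p)-H'(x_q).
\end{equation}
The terms $H'(x_p)-H'(x_q)$ telescope around the walk, with an error of at most $K$ at each jump.

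If $C^i$ contains no low singularity, then $H''\le K$ on $Q$, and we get $n\le KN$. Fix $\beta$ and start the walk with any one block. Then $N\le KD$, which proves item 2.

For item 1 take $\beta=D^{-1/(12d)}$, so that $N\le KD^{13/12}$. Call a block \emph{exceptional} if $H''(x_p)>2D^{2/3}$. Such a block starts near a low singularity, so $H'(x_p)=0$. Since $H'$ is Lipschitz along orbits, $H'(x_q)\le H'(x_m)+K\le K(m-p)$. For exceptional blocks we may thus replace \eqref{e:tel} by
\[
\lambda(m-p)\le K(m-p)+H'(x_p)-H'(x_q).
\]
Summing over all blocks and using \eqref{e:n}, we find
\begin{equation}\label{e:exc}
n\le KND^{2/3}+K\sum_{\text{exceptional}}(m-p).
\end{equation}

Consider two exceptional blocks which start near the same singularity, at steps $p<p'$ of the walk with $p'-p\le D^{7/6}$. Since $A_q\le A_p$ on every block, the sum of the $a_k$ between these steps is at most $-\lambda(p'-p)$. The corresponding sum for $Q'$ is at most $-\lambda(p'-p)/2$. By Lemma \ref{l:index}(2), it is also at least $-KD-KD^{-5/9}(p'-p)$. Therefore $p'-p\le KD$.

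The intervals $[p,m]$ have disjoint interiors, and each has length at most $KD$ by Lemma \ref{l:block}. There are finitely many singularities. So the exceptional intervals which start in a window of $D^{7/6}$ steps have total length at most $KD$. The last sum in \eqref{e:exc} is thus at most $KD(1+nD^{-7/6})$. For large $D$ the term containing $n$ is absorbed on the left, and $n\le KD^{13/12+2/3}=KD^{7/4}$.
\end{proof}

\subsection{Removing the deep visits}

In the next statement, only the depth of $I$ is bounded in advance.

\begin{Proposition}\label{p:descent}
Let $I$ be a segment of $Q$ of depth at most $D$ with $|I|\le\frac12D^{13/12}$. There are $Y'$ with $\|Y'-Y\|_{C^1}\le1/D$ and a periodic orbit $Q'$ of $Y'$ of index $i$, depth at most $17D$ and period at most $KD^{7/4}$, with a segment which $KD^{-1/(12d)}$-follows $I$.
\end{Proposition}

\begin{proof}
Put $D_k=2^kD$. The orbit $Q$ has depth at most $D_k$ for some $k$. We lower $k$ one unit at a time, keeping a marked segment which follows $I$. The marked segment will always have depth at most $D+1$ and duration at most $D^{13/12}$.

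Suppose that the current orbit has depth at most $D_k$, with $k\ge5$. By Proposition \ref{p:short}(1), we may replace it by one of period at most $KD_k^{7/4}$. Now treat the singularities $\sigma\in C$ in turn. By Lemma \ref{l:free}, there is a $D_k$-free radius $r$ at $\sigma$ for the whole orbit. If there is no core, we do nothing.

If there is a core, then $\Ind_p(\sigma)=i$ by Lemma \ref{l:index}(1). The marked segment is too shallow to meet $\BB(3r)$, so it lies in a link. Close this link by Lemma \ref{l:close}. The index remains $i$, the marked segment is unchanged, and the period grows by at most $KD_k^{1/6}$. No visit to another singularity is added.

In either case the depth near $\sigma$ is now at most $D_k/3+KD_k^{1/6}$. When all singularities have been treated, the orbit has depth at most $D_{k-1}$.

This stage changes the vector field by at most $K\exp(-cD_k^{1/6})$, and moves the marked segment by a relative error of at most $KD_k^{-1/(12d)}$. The sums over all $k$ are at most $1/D$ and $KD^{-1/(12d)}$, however large the initial $k$ is. So all the orbits remain close, and the marked segment keeps the stated bounds. On reaching $D_4=16D$, apply Proposition \ref{p:short}(1) once more.
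\end{proof}

\begin{proof}[Proof of Theorem \ref{t:top}]
First let $\sigma$ be a singularity in $C^i$. For large $D$ there is a close orbit of index $i$ with a point of depth $D$ near $\sigma$. Apply Proposition \ref{p:descent} with $I$ reduced to this point. We get an orbit of index $i$ and period at most $D^{9/5}$ which passes near $\sigma$ at depth at least $D-1$. It has a $D$-free radius at $\sigma$ and a core. By Lemma \ref{l:index}(1), $\Ind_p(\sigma)=i$. Thus $C^i$ contains no low singularity.

Now let $\mu$ be ergodic on $C^i$ with $\mu(\Sing(X))=0$. By Birkhoff's theorem and recurrence, there is a generic point $x$ of $\mu$ with $h(\phi_tx)=o(t)$. Fix $\delta>0$, let $\ell\to\infty$, and put $D=\delta\ell$. Approximate $\phi_{[0,\ell]}(x)$ by segments of depth at most $D$ on periodic orbits of index $i$, for vector fields tending to $X$. Proposition \ref{p:descent} gives orbits $Q'_\ell$ of depth at most $17\delta\ell$. They contain segments $I'_\ell$ of duration $(1+o(1))\ell$ whose empirical measures tend to $\mu$.

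By Proposition \ref{p:short}(2), the blocks of $Q'_\ell$ have at most $K\delta\ell$ steps. Since $A_q\le A_p$ on each block, the sum of the $a_k$ over any $n$ consecutive steps is at most $-\lambda n+K\delta\ell$. This holds for every base point and every choice of period. Apply it to unit steps along $I'_\ell$, and average over their initial phase. Letting $\ell\to\infty$ and using the continuity of the splitting, we obtain
\[
\int\log\|\psi^*_1|_E\|\,d\mu\le-\lambda+K\delta .
\]
For small $\delta$ the right side is negative. So $\mu$ has at least $i$ negative exponents, and its periodic index is $i$.
\end{proof}

\section{The top index fills the class}

We now prove Theorem \ref{t:all}.

\begin{Lemma}\label{l:limit}
Let $Q_n$ be periodic orbits of $Y_n\to X$ whose invariant probability measures converge to a measure on $C^i$. Then $Q_n$ has index $i$ for large $n$. Moreover, $C^i$ has a neighborhood $W$ such that every chain transitive subset of $C\cap W$ lies in $C^i$.
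\end{Lemma}

\begin{proof}
Pass to a subsequence of constant index $j\le i$ along which the lifted measures converge to a measure $\nu$ on $\cB^j$. If $j<i$, then $F\neq0$ over $\cB^j$. Lemma \ref{l:liao}, averaged over the base point, gives $\int\log m(\psi^-_T|_F)\,d\nu\ge\eta T$, because the scalar factors cancel around a periodic orbit. For some ergodic component of $\nu$, the cocycle $\psi^-_t$ then has at least $d-1-j$ positive exponents. By Theorem \ref{t:top} and Lemma \ref{l:exp} it also has at least $i$ negative ones. This is impossible, so $j=i$.

It follows by compactness that all periodic orbits lying in a small neighborhood of $C^i$, for vector fields near $X$, have index $i$. Take a smaller neighborhood $W$ containing no singularity outside $C^i$. By Lemma \ref{l:bc}, every regular point of a chain transitive subset of $C\cap W$ belongs to $C^i$.
\end{proof}

\begin{Lemma}\label{l:isol}
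There are a maximal chain transitive subset $\Lambda$ of $C^i$ and a compact neighborhood $U$ of $\Lambda$ such that $\Lambda$ is the maximal invariant set of $C\cap U$.
\end{Lemma}

\begin{proof}
Call the maximal chain transitive subsets of $C^i$ \emph{pieces}. If every piece contains a singularity, there are finitely many pieces, and we take any of them as $\Lambda$. Otherwise take a piece $\Lambda$ without singularities. It is a hyperbolic set by Theorem \ref{t:top} and Lemma \ref{l:exp}.

In the second case, suppose that other pieces $\Lambda_n$ accumulate on $\Lambda$. Their Hausdorff limits are chain transitive, hence lie in $\Lambda$. For large $n$, the stable manifold theorem gives an orbit from $\Lambda$ to $\Lambda_n$ and an orbit back, both near $\Lambda$. Together with $\Lambda$ and $\Lambda_n$ they form a chain transitive subset of $C\cap W$. This contradicts Lemma \ref{l:limit} and the maximality of $\Lambda$.

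In both cases $\Lambda$ has a compact neighborhood $U\subset W$ which meets no other piece. If a full orbit lies in $C\cap U$, its $\alpha$- and $\omega$-limit sets lie in $C^i$ by Lemma \ref{l:limit}, hence in $\Lambda$. Its union with $\Lambda$ is then chain transitive, so it lies in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
Suppose that $\Lambda\ne C$, and shrink $U$ so that $C\not\subset U$.

\begin{quote}
\textbf{Claim.} There is a point $p_0\notin\Lambda$ with the following property. Arbitrarily near $X$ there is a vector field $Y$, equal to $X$ near $\Lambda$, with an orbit $\Gamma$ which passes arbitrarily near $p_0$ and has both limit sets in $\Lambda$.
\end{quote}

Consider finer and finer pseudo-orbits in $C$ which start in $\Lambda$ and leave $U$. Their first exit points accumulate on a point $x\in C\cap\partial U$ whose backward orbit lies in $U$. Thus $\alpha(x)\subset\Lambda$. By Lemma \ref{l:bc}, $x$ lies on periodic orbits $Q_n$ of vector fields $Y_n\to X$. These orbits come arbitrarily near $\Lambda$, and they accumulate only on $C$.

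Let $U_k$ be the open $1/k$-neighborhood of $\Lambda$, with $k$ large. By Lemma \ref{l:isol} there is $t_k$ such that every half-orbit contained in $C\cap U$ stays in $U_{2k}$ after time $t_k$. For $n$ large in terms of $k$, a cut-off gives a vector field $Z_k$ equal to $X$ on $U_{2k}$ and to $Y_n$ outside $U_k$. We may arrange that $Z_k\to X$, and that the flows of $Z_k$ and $X$ are $1/k$-close for $|t|\le t_k$.

The component of $Q_n\setminus U_k$ containing $x$ is an orbit segment of $Z_k$. Let $y_k$ and $z_k$ be its first and last points on $\partial U$. Along a subsequence they converge to points $y,z\in C\cap\partial U$. The parts of the segment before $y_k$ and after $z_k$ lie in $U$, and their durations tend to infinity. Hence the backward orbit of $y$ and the forward orbit of $z$ lie in $U$. So $\alpha(y)\cup\omega(z)\subset\Lambda$, and $y,z$ are neither singular nor periodic. Put $p_0=\phi_{-1}(y)$. If $y$ and $z$ lie on one orbit, the claim holds with $Y=X$. Assume that they do not.

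The backward $Z_k$-orbit of $y_k'=\phi^{Z_k}_{t_k}\phi^X_{-t_k}(y)$ is $1/k$-close to the backward $X$-orbit of $y$, and eventually coincides with it. Define $z_k'$ in the same way for the forward orbit of $z$.

Fix a neighborhood $\cU$ of $X$. Lemma \ref{l:hay} at $z$ gives a time $L$ and a neighborhood $\cU_1$. Apply the lemma at $y$ with $\cU_1$ in place of $\cU$. Choose the two tubes thin, and then $k$ large. The tubes are disjoint from each other and from a neighborhood of $\Lambda$. They also miss the backward orbit of $p=\phi^{Z_k}_{-1}(y_k')$ and the forward orbit of $q=\phi^{Z_k}_{L+1}(z_k')$, and the tube at $y$ misses the forward orbit of $z'_k$.

A perturbation in the tube at $y$ puts $z_k$ on the forward orbit of $p$. A second one, in the tube at $z$, puts $q$ on the forward orbit of $p$. The orbit of $p$ now has both limit sets in $\Lambda$, and $p$ is near $p_0$. This proves the claim.

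For $Y$ as in the claim, $\Lambda\cup\Gamma$ is chain transitive, and all its invariant measures are carried by $\Lambda$. Apply Lemma \ref{l:bc} to the star vector field $Y$ and to this set. We get periodic orbits which pass near $p_0$ and whose measures are as near as we wish to measures on $\Lambda$. Let $Y\to X$. By Lemma \ref{l:limit} these orbits have index $i$. Any Hausdorff limit of them is a chain transitive subset of $C^i$ which meets $\Lambda$ and contains $p_0$. This contradicts the maximality of $\Lambda$. Hence $C=\Lambda\subset C^i$.
\end{proof}

\section{A star flow with infinitely many classes}

We complete the proof of Theorem C. The example is a geometric Lorenz flow whose return map has a gap. The gap allows an expanding map to be infinitely renormalizable. This period-doubling pattern is known for contracting Lorenz maps \cite{ACT} and for the doubling map with a hole \cite{GS}.

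Put $a=1/100$. Consider odd maps $f$ on $\{a<|x|\le p\}$ with $f'>1$, $f(p)=p$ and $f(a^+)=-v$, where $a\le v\le p$. A continuous family of such maps, indexed by a compact interval, is \emph{full} if $v=a$ at one end, $v=p$ at the other, and $a<v<p$ in between. Continuity refers to the branches extended to $|x|=a$.

If $v>a$, there is a unique $q\in(a,v)$ with $f(q)=-q$. The map $Rf=f^2$ on $\{a<|x|\le q\}$ is odd, has derivative greater than $1$, fixes $q$, and satisfies $Rf(a^+)=-f(v)$. In a full family, $f(v)$ tends to $-a$ at one end and equals $p>q$ at the other. So $Rf$ is a full family over a compact interval interior to the original one.

Start with
\[
f(x)=\operatorname{sgn}(x)\big(\sqrt{|x|-a}-v\big),\qquad a<|x|\le1/4,\quad a\le v\le1/10 .
\]
Here $f'>1$, and $f$ has a unique fixed point $p\in(a,1/4)$. We have $v<p$ for $v=a$, and $v>p$ for $v=1/10$. So a subinterval of parameters gives a full family. By nested intervals there is a parameter for which all $R^nf=f^{2^n}$ are defined. Their data $v_n,p_n$ satisfy
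\[
a<p_{n+1}<v_n<p_n .
\]
By induction on $n$, the iterates $f^k((a,p_n])$ with $0<k<2^n$ lie in $\{|x|\ge p_n\}$. Fix this parameter and $b\in(v_0,p_0)$. Then $f$ maps $\{a<|x|\le b\}$ into a compact subset of $(-b,b)$.

We realize $f$ by the geometric Lorenz construction \cite{GuW,AP}, with one change. In the box $|x|\le a+1$, $|y|\le1$, $0\le z\le1$, take
\[
\dot x=u(x),\qquad \dot y=-\kappa y,\qquad \dot z=-z .
\]
Here $\kappa$ is large, and $u$ is smooth and odd, with $u'(0)<0$, $u<0$ on $(0,a)$, and $u(x)=2(x-a)$ for $x\ge a/2$. There are a sink at the origin and two saddles at $(\pm a,0,0)$.

Let $\Sigma=\{|x|\le b,\ |y|\le1,\ z=1\}$. Points of $\Sigma$ with $|x|<a$ go to the sink. Those with $|x|>a$ leave through a face $x=\pm(a+1)$ at height $z=\sqrt{|x|-a}$. As in the usual construction, two flow tubes bring them back to disjoint strips of $\Sigma$, at abscissa $\pm(z-v)$, while preserving and strongly contracting the lines parallel to the $y$-axis. This gives a trapping region whose return map is a fiber contraction over $f$. If $d>3$, take the product with a strong linear contraction. Embed the region in $M$, and extend the field to the complement as a gradient-like field with hyperbolic zeros.

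Let $\Lambda$ be the maximal invariant set of the region, with the basin of the sink removed. Over $\Lambda$ the fibers give a strong stable bundle. In the two-dimensional quotient, area grows at rate $1$ near the saddles and is multiplied by $f'(x)$ at each return. Moreover, $\log f'(x)$ is bounded below by a positive multiple of the return time $-\frac12\log(|x|-a)+O(1)$. So $\Lambda$ is positively singular hyperbolic. The rest of the chain recurrent set consists of finitely many hyperbolic singularities. The field is therefore multi-singular hyperbolic, and hence star.

For $n\ge1$, the contraction of the fibers gives a periodic orbit $\gamma_n$ over the $f$-orbit of $p_n$. All its crossings of $\Sigma$ have $|x|\ge p_n$. Fix $n$ and $s\in(v_n,p_n)$. The two branches of $f^{2^n}$ on $\pm[a,s]$, extended continuously at $\pm a$, take values in a compact subset of $(-s,s)$.

Consider a sufficiently fine pseudo-orbit which crosses $\Sigma$ at abscissa $x$. Unless it is captured by the sink, its next crossing has abscissa near $f(x)$. For $|x|$ near $a$ this means the one-sided limit, since the pseudo-orbit leaves the saddle along an unstable separatrix. So if it starts with $|x|<s$, it again has $|x|<s$ at every $2^n$-th crossing. It cannot reach $\gamma_n$, because it could then be continued along $\gamma_n$ forever.

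For $k>n$, the orbit $\gamma_k$ crosses $\Sigma$ at $p_k<s$. Hence $\gamma_k$ and $\gamma_n$ lie in different chain recurrent classes. This proves Theorem C.\hfill$\Box$

\end{document}
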